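\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{A formula for the rank of a compact $p$-adic Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For every prime $p$ and every compact $p$-adic Lie group $G$ we
  determine the rank of a Sylow pro-$p$ subgroup of $G$ in terms of
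  $\dim(G)$ and the finite subgroups of $G$.  If $G$ has no
  non-trivial finite normal subgroup, we also determine $\rk(G)$.  For
  $p=2$ it equals $\dim(G)+e$, where $2^e$ is the largest order of an
  elementary abelian $2$-subgroup.  In particular, rank and dimension
  agree for all torsion-free compact $p$-adic Lie groups.

  The main step is to show that $d$-maximal pro-$2$ groups are finite.
  These results answer two questions of Klopsch.  We also construct
  $d$-maximal finite $2$-groups of unbounded derived length, and we
  prove that every $n$-dimensional Bieberbach group can be generated
  by $n$ elements.
\end{abstract}

\keywords{compact $p$-adic Lie group, rank, dimension, $d$-maximal
  group}
\subjclass[2020]{20E18, 22E20, 20D15, 20H15}

\maketitle

\section{Introduction}

A compact $p$-adic Lie group $G$ has two natural measures of size.
One is its dimension $\dim(G)$ as a manifold.  The other is its
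\emph{rank} $\rk(G)$, the largest value taken by the minimal number of
generators $d(H)$ on the closed, or equivalently the open, subgroups
$H$ of $G$.  The two agree for uniform pro-$p$ groups, and therefore
$\rk(G)\geq\dim(G)$ in general; see \cite{DDMS}.  The purpose of this
paper is to compute the difference.

Write $\pi(G)$ for the largest finite normal subgroup of $G$, and
$\rk_\ell(G)$ for the rank of a Sylow pro-$\ell$ subgroup.  For odd
$p$ and $\pi(G)=1$, Klopsch \cite[Theorems~1.3 and~1.4]{Kl} proved
that
\[
  \rk_p(G)=\dim(G)\quad\text{and}\quad
  \rk(G)\leq\max\{\dim(G),\rk_2(G)\}+1 .
\]
He left open the problem of relating rank and dimension for $p=2$,
where the first equality fails, and asked in particular whether
$\rk(G)=\dim(G)$ holds for all torsion-free $G$
\cite[Question~1.1]{Kl}.  Later Conte and Klopsch \cite{CK} showed,
for all $p$, that the rank is attained in an explicit finite quotient
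of $G$.  Our main result has no restriction on $p$ or on~$G$.

\begin{thm}\label{thm:A}
  Let $G$ be a compact $p$-adic Lie group.  Then
  \[
    \rk_p(G)=\dim(G)+\max_F d(F),
  \]
  where $F$ runs over the finite $p$-subgroups of $G$ such that
  $x^2\in\pi(G)$ for all $x\in F$.
\end{thm}

For odd $p$ the maximum is just $\rk_p(\pi(G))$, and the formula can
be deduced from \cite{Kl}; the new case is $p=2$.  A torsion-free
compact $p$-adic Lie group is a pro-$p$ group, so Klopsch's question
has a positive answer.

\begin{cor}
  For every prime $p$, every torsion-free compact $p$-adic Lie group
  $G$ satisfies $\rk(G)=\dim(G)$.
\end{cor}

To describe the full rank we use the adjoint action of $G$ on its
$\Q_p$-Lie algebra $\g$.  For odd $p$ we put $\varepsilon(G)=1$ if one
of the following conditions holds, and $\varepsilon(G)=0$ otherwise.
\begin{enumerate}
\item[(a)] Some element of finite order acts on $\g$ as a scalar
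  different from~$1$.
\item[(b)] We have $p=3$, there is a subgroup $F\cong C_3^k$, with
  $k\geq1$, whose fixed space $\g^F$ has codimension $2k$, and some
  element of finite order inverts $F$ and acts on $\g^F$ as $-1$.
\end{enumerate}

\begin{thm}\label{thm:B}
  Let $G$ be a compact $p$-adic Lie group of dimension $n\geq1$ with
  $\pi(G)=1$.
  \begin{enumerate}
  \item[(1)] If $p=2$, then $\rk(G)=n+e$, where $2^e$ is the largest
    order of an elementary abelian $2$-subgroup of $G$.
  \item[(2)] If $p$ is odd, then
    $\rk(G)=\max\{n+\varepsilon(G),\rk_2(G)\}$.
  \end{enumerate}
\end{thm}

\begin{cor}\label{cor:sharp}
  The largest rank of a compact $p$-adic Lie group $G$ of dimension
  $n\geq1$ with $\pi(G)=1$ is
  \[
    \begin{cases}
      2n & \text{if $p=2$,}\\
      \max\{n+1,\lfloor 3n/2\rfloor\} & \text{if $p\equiv1\bmod 4$,}\\
      n+1 & \text{if $p\equiv3\bmod 4$.}
    \end{cases}
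  \]
\end{cor}

\begin{rem}
  The $3$-dimensional group $\PGL_2(\Z_p)$ has rank $5$ for $p=2$,
  rank $4$ for $p=3$ and rank $3$ for $p\geq5$.  For $p=3$, condition
  (b) is met by a subgroup isomorphic to $\Sym(3)$.
\end{rem}

A finitely generated pro-$p$ group $P$ is \emph{$d$-maximal} if all
its proper open subgroups need fewer generators than $P$.  For odd $p$
such groups have class at most $2$, by Laffey's adaptation \cite{La}
of an argument of Thompson; see also \cite{GK}.  This argument breaks
down for $p=2$, where Minh \cite{Mi} found an example of class~$3$.
Klopsch \cite[Question~1.6]{Kl} asked whether $d$-maximal pro-$2$
groups are soluble, and Aiech, Zekraoui and Guerboussa
\cite[Section~5]{AZG} conjectured that they are finite.  Whether the
finite ones have bounded class, or bounded derived length, is asked in
\cite{AZG,ES,LSS}.  We settle these problems.

\begin{thm}\label{thm:C}
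  \textup{(1)} Every $d$-maximal pro-$2$ group is finite.

  \textup{(2)} Every finite $2$-group is a section of a $d$-maximal
  finite $2$-group.  In particular, $d$-maximal $2$-groups have
  unbounded derived length.
\end{thm}

Theorem~\ref{thm:B} also yields a conjecture of Dekimpe and Penninckx
on fundamental groups of closed flat manifolds; see \cite{Ch} for the
conjecture and for earlier special cases.

\begin{thm}\label{thm:D}
  Every $n$-dimensional Bieberbach group can be generated by $n$
  elements.
\end{thm}

Our proof of Theorem~\ref{thm:C}(1) combines Thompson's argument with
a dimension count over $\overline{\F}_p$.  We show that the zero set
of the squaring map is a union of subspaces defined over $\F_2$.  This
step is modelled on Serre's theorem about ideals closed under Steenrod
operations \cite{Se}; the corresponding quadratic maps were studied by
Pakianathan and Yal\c{c}\i n \cite{PY}.  We then shrink an open
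subgroup towards a finite one without losing generators, and so reduce
to finite groups acting on lattices.  There we use the results of
\cite{Kl} on finite linear groups.  Theorems~\ref{thm:B}
and~\ref{thm:D} and Corollary~\ref{cor:sharp} depend on the
classification of finite simple groups, through a theorem of Lucchini.
Theorems~\ref{thm:A} and~\ref{thm:C} do not.

\smallskip

\noindent\textit{Notation.}  Subgroups of profinite groups are closed,
and generation is topological.  We write $\Phi(P)$ for the Frattini
subgroup and $\gamma_i(P)$ for the terms of the lower central series.
Commutators and Lie brackets are left-normed, with
$[y,x]=y^{-1}x^{-1}yx$ in groups, and $[y,{}_p\,x]=[y,x,\dots,x]$ with
$p$ entries $x$.  A lattice in a $\Q_p$-vector space is the
$\Z_p$-span of a basis.  For a finite $p$-group $F$ and a finitely
generated $\Z_pF$-module $M$, the minimal number of module generators
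is $d_F(M)=\dim M/(pM+[M,F])$.  Thus $d(F\ltimes M)=d(F)+d_F(M)$.

\section{Finiteness of $d$-maximal pro-$p$ groups}\label{sec:max}

For Theorem~\ref{thm:B}(2) we have to carry along an automorphism.  In
this section and the next, $\langle\alpha\rangle$ is a finite cyclic
group of order prime to $p$, and $\lambda\in\F_p^*$ has order $q$,
where $q$ is $1$ or a prime dividing the order of $\alpha$.  If
$\langle\alpha\rangle$ acts on a finitely generated pro-$p$ group $P$,
let $d_\lambda(P)$ be the multiplicity of $\lambda$ as an eigenvalue
of $\alpha$ on $P/\Phi(P)$.  Call $P$ \emph{$\lambda$-maximal} if
$d_\lambda(H)<d_\lambda(P)$ for all proper open $\alpha$-invariant
subgroups $H$.  This property passes to quotients by invariant normal
subgroups contained in $\Phi(P)$.  For Theorems~\ref{thm:A}
and~\ref{thm:C}(1) only the case $\alpha=1$, $\lambda=1$ is needed.

\begin{thm}\label{thm:finite}
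  Every $\lambda$-maximal pro-$p$ group is finite.
\end{thm}

Let $P$ be $\lambda$-maximal.  Put $P_i=\gamma_i(P)$ and
$L_i=P_i/P_{i+1}$, so that $\bigoplus L_i$ is a graded Lie ring.  Note
that $q=p-1$ occurs only for $p\in\{2,3\}$.  Part (1) of the next
lemma is close to results in \cite[Section~3]{LSS}.

\begin{lem}\label{lem:powers}
  \textup{(1)} Each $L_i$ is a finite elementary abelian group on
  which $\alpha$ acts as $\lambda^i$, and $P_i^p\leq P_{i+q}$.

  \textup{(2)} Taking $p$th powers induces a map
  $c\colon L_1\to L_{q+1}$ and a linear map $t\colon L_2\to L_{q+2}$.
  For $x,y\in L_1$,
  \begin{equation}\label{equ:ad}
    [y,c(x)]=
    \begin{cases}
      t[y,x] & \text{if $q<p-1$,}\\
      t[y,x]+[y,{}_p\,x] & \text{if $q=p-1$.}
    \end{cases}
  \end{equation}
\end{lem}

\begin{proof}
  (1) By maximality, the preimage of the $\lambda$-eigenspace of
  $P/\Phi(P)$ is $P$.  So $\lambda$ is the only eigenvalue on the
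  composition factors of $A=P/P_2P^{p^2}$.  Hence
  $d_\lambda(\Omega_1(A))=d_\lambda(P)$, which forces $A=\Omega_1(A)$.
  Thus $L_1$ is elementary abelian, and the assertions about $L_i$
  follow.  The group $P_i/P_{i+q}$ has class at most $q<p$, so it is a
  Lie ring under the Lazard correspondence.  Its factors
  $L_i,\dots,L_{i+q-1}$ carry distinct eigenvalues of $\alpha$.
  Therefore its additive group is their direct sum, and
  $P_i^p\leq P_{i+q}$.

  (2) We use the congruence $(xy)^p\equiv x^py^p$ modulo
  $\gamma_2(H)^p\gamma_p(H)$, where $H=\langle x,y\rangle$.  For
  $x\in P$ and $y\in P_2$ the error lies in $P_3^pP_{p+1}\leq
  P_{q+2}$.  For $x,y\in P_2$ it lies in $P_4^pP_{2p}\leq P_{q+3}$.
  Together with (1), this gives $c$ and $t$.

  Now let $x,y\in P$ and $u=[y,x]$, so that
  $[y,x^p]=(ux^{-1})^px^p=u\,u^x\cdots u^{x^{p-1}}$.  If $q<p-1$, this
  is congruent to $u^p$ modulo $P_3^pP_{p+1}\leq P_{q+3}$.  If
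  $(p,q)=(2,1)$, it equals $u^2[u,x]$.  If $(p,q)=(3,2)$, it is
  congruent to $u^3[u,x]^3[u,x,x]\equiv u^3[u,x,x]$ modulo $P_5$.
\end{proof}

For a subspace $X\leq L_1$, let $S(X)\leq L_{q+1}$ be the span of
$c(X)$ and of all $[x_1,\dots,x_{q+1}]$ with $x_i\in X$.

\begin{lem}\label{lem:codim}
  Every proper subspace $X$ of $L_1$ satisfies
  $\codim S(X)<\codim X$.
\end{lem}

\begin{proof}
  Factoring out the preimage of $S(X)$ in $P_{q+1}$, we may assume
  that $P_{q+2}=1$ and $S(X)=0$.  Let $H$ be minimal among the
  invariant subgroups with image $X$ in $L_1$.  By Maschke's theorem,
  $H\cap P_2=\Phi(H)$.  As $S(X)=0$, we have $H^p=\gamma_{q+1}(H)=1$.
  So $\Phi(H)=\gamma_2(H)$ involves only the eigenvalues
  $\lambda^2,\dots,\lambda^q$, none of which is $\lambda$.  Hence $H$
  meets the central subgroup $P_{q+1}$ trivially, and
  \[
    \dim X+\dim L_{q+1}=d_\lambda(H\times P_{q+1})<d_\lambda(P)
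    =\dim L_1 . \qedhere
  \]
\end{proof}

\begin{lem}\label{lem:thompson}
  If $q<p-1$, then $L_{q+2}=0$.  If $q=p-1$, then $t$ is surjective.
\end{lem}

\begin{proof}
  Otherwise choose a non-zero linear form $\varphi$ on $L_{q+2}$,
  which vanishes on $t(L_2)$ if $q=p-1$.  The pairing $\varphi[z,x]$
  on $L_{q+1}\times L_1$ is non-zero, so its kernels $Z\leq L_{q+1}$
  and $X\leq L_1$ have the same positive codimension.

  Let $y\in L_1$.  For $x_i\in X$, the Jacobi identity expresses
  $[y,[x_1,\dots,x_{q+1}]]$ as a combination of left-normed brackets
  ending in some $x_i$, and $\varphi$ kills these.  For $x\in X$ it
  also kills $[y,c(x)]$.  This is immediate from \eqref{equ:ad} if
  $q=p-1$, and otherwise \eqref{equ:ad} gives $[y,c(x)]=[c(y),x]$.
  Thus $S(X)\leq Z$, contrary to Lemma~\ref{lem:codim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
  By Lemma~\ref{lem:thompson} we may assume that $q=p-1$, so
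  $p\in\{2,3\}$.  We first reduce to the case where $t$ is injective.

  Put $N=P_2$.  Since $t$ is onto, $P_{p+1}=N^pP_{p+2}$, and hence
  $P_{p+1}=N^p$.  For $p=3$ this gives $[N,N]\leq N^3$.  For $p=2$,
  the group $P_4/P_5$ is generated by the elements
  $[z^2,x]\equiv[z,x]^2$ with $z\in N$ and $x\in P$.  Here
  $[z,x]\in w^2P_4$ for some $w\in N$, so $[z,x]^2\in w^4P_5$.  Hence
  $P_4\leq N^4P_5$, and $[N,N]\leq P_4\leq N^4$.  In both cases $N$ is
  powerful.  By \cite[Theorem~4.20]{DDMS}, its torsion elements form a
  finite characteristic subgroup with uniform quotient.  Factoring out
  this subgroup, we may assume that $N$ is uniform.  Then taking $p$th
  powers is an isomorphism $N/N^p\to N^p/N^{p^2}$ of $P$-modules.  The
  induced map on coinvariants is $t$, which is therefore bijective.

  Extend the bracket and $t$ linearly to $\K=\overline{\F}_p$, and let
  $\sigma$ be the Frobenius map $x\otimes\xi\mapsto x\otimes\xi^p$ on
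  $L_1\otimes\K$.  By Jacobson's formula,
  \[
    J(x_1,\dots,x_s)=(x_1+\dots+x_s)^p-x_1^p-\dots-x_s^p
  \]
  is a Lie polynomial in the free associative $\F_p$-algebra.  In two
  variables it is $[x,y]$ for $p=2$, and $[y,x,x]+[x,y,y]$ for $p=3$.
  Collecting $(xy)^p$ modulo $P_{p+1}$ shows that
  \begin{equation}\label{equ:add}
    c(x+y)=c(x)+c(y)+J(x,y)
  \end{equation}
  on $L_1$.  Choose a basis $e_1,\dots,e_s$ of $L_1$ and define
  $\tilde c\colon L_1\otimes\K\to L_p\otimes\K$ by
  \[
    \tilde c\Bigl(\sum\xi_ie_i\Bigr)
    =\sum\xi_i^pc(e_i)+J(\xi_1e_1,\dots,\xi_se_s).
  \]
  This is a homogeneous polynomial map of degree $p$, defined over
  $\F_p$.  It satisfies \eqref{equ:add} by the definition of $J$, and
  hence it extends $c$.  We have
  $[y,J(x_1,\dots,x_s)]=[y,{}_p\sum x_i]-\sum[y,{}_p\,x_i]$.  Applying
  \eqref{equ:ad} to the $e_i$, we obtain
  \begin{equation}\label{equ:frob}
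    [y,\tilde c(x)]=t[y,\sigma x]+[y,{}_p\,x]
    \qquad\text{for all }x,y\in L_1\otimes\K .
  \end{equation}

  Let $\mathcal Z$ be the zero set of $\tilde c$.  It is
  $\sigma$-stable, contains $0$ and is defined by $\dim L_p$
  equations, so its codimension is at most $\dim L_p$.  Let
  $x\in\mathcal Z$.  As $t$ is injective, \eqref{equ:frob} shows that
  $[y,x]=0$ implies $[y,\sigma x]=0$.  The same holds for each
  $\sigma^jx$ in place of $x$.  Starting from
  $[\sigma^ix,\sigma^ix]=0$, we get $[\sigma^ix,\sigma^jx]=0$ for all
  $j\geq i$.  The span of the $\sigma^ix$ is $\sigma$-stable, so it
  equals $X\otimes\K$ for some $X\leq L_1$.  The bracket vanishes on
  this span, and by \eqref{equ:add} so does $\tilde c$.  Thus
  $S(X)=0$.

  It follows that $\mathcal Z$ is covered by the finitely many spaces
  $X\otimes\K$ with $S(X)=0$.  One of them must satisfy
  $\codim X\leq\dim L_p=\codim S(X)$.  Lemma~\ref{lem:codim} gives
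  $X=L_1$.  Hence $L_p=S(L_1)=0$, and $P$ is finite.
\end{proof}

This proves the first part of Theorem~\ref{thm:C}.  The second part is
not used in later sections.

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
  Let $E$ be an elementary abelian $2$-group.  Call a finite
  $\Z_2E$-module $M$ \emph{tight} if $[M,E]\leq2M$ and $d_E(M')<d(M)$
  for all proper submodules $M'$.  Let $\Lambda(E)\subset\Q E$ be the
  ring generated by $1$ and the idempotents $(1-g)/2$, $g\in E$.

  We claim that $M=\Lambda(E)/2I$ is tight for every $E$-module $I$
  with $\Z E\leq I\leq\Lambda(E)$.  Clearly $[M,E]\leq2M$ and
  $d(M)=|E|$.  Suppose that $d_E(\Lambda'/2I)\geq|E|$ for a submodule
  $\Lambda'$.  As $\Lambda'\cong\Z^{|E|}$, this means that
  $2I+[\Lambda',E]\leq2\Lambda'$.  So $\Lambda'$ contains $1$ and is
  stable under all $(1-g)/2$.  Thus $\Lambda'=\Lambda(E)$, as claimed.

  Now let $E$ have basis $g_1,\dots,g_m$, where $m\geq2$, and put
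  $M=\Lambda(E)/2\Z E$.  The products
  $u_S=\prod_{i\in S}(1-g_i)/2$ form a basis of $\Lambda(E)$, and the
  $2^{|S|}u_S$ form a basis of $\Z E$.  So the image $u$ of
  $u_{\{1,\dots,m\}}$ generates a direct summand of $M$ of order
  $2^{m+1}$.  For $1\leq i<j\leq m$, let the direct power $A=E^{m-1}$
  act on $M_{ij}=M^{\otimes(j-i)}$ through its factors $i,\dots,j-1$.
  Since $\Lambda(E)^{\otimes s}=\Lambda(E^s)$, the claim shows that
  each $M_{ij}$ is tight.

  Make $R=\bigoplus M_{ij}$ into a nilpotent associative ring by
  setting $ab=2\,a\otimes b\in M_{ik}$ for $a\in M_{ij}$ and
  $b\in M_{jk}$, all other products being zero.  The group
  $P=A\ltimes(1+R)$ maps onto $A\times R/2R$, so
  $d(P)\geq d(A)+\sum d(M_{ij})$.  Moreover, $1+R$ has an
  $A$-invariant central series with factors $M_{ij}$.  Let $H\leq P$
  have image $B$ in $A$ and induce the subgroups $H_{ij}\leq M_{ij}$
  in this series.  Then
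  \[
    d(H)\leq d(B)+\sum d_B(H_{ij})\leq d(A)+\sum d(M_{ij}).
  \]
  Equality forces $B=A$, and then $H_{ij}=M_{ij}$ for all $i,j$.
  Hence $P$ is $d$-maximal.

  Finally, the elements $f_{ij}=2^{j-i-1}u^{\otimes(j-i)}\in M_{ij}$
  are non-zero and satisfy $f_{ij}f_{jk}=f_{ik}$.  So the subgroup
  $1+\sum\Z f_{ij}$ maps onto the group of upper unitriangular
  $m\times m$ matrices over $\F_2$.  Every finite $2$-group embeds in
  the latter for some $m$.
\end{proof}

\section{Reduction to lattices}

\begin{lem}\label{lem:descent}
  Let $\langle\alpha\rangle$ act on a pro-$p$ group $P$ of finite
  rank, and let $U_1\geq U_2\geq\cdots$ be open characteristic
  subgroups with trivial intersection.  Then there is a finite
  invariant subgroup $F$ with the following property: for every $i$
  there is an open invariant subgroup $H$ such that $F\leq H\leq FU_i$
  and $d_\lambda(H)\geq d_\lambda(P)$.
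\end{lem}

\begin{proof}
  Call an invariant subgroup, finite or not, \emph{good} if it has the
  stated property.  Then $P$ is good.  Let $K$ be the intersection of
  a chain of good subgroups.  By compactness each $KU_i$ contains a
  member of the chain, so $K$ is good.  By Zorn's lemma there is a
  minimal good subgroup $F$.  In view of Theorem~\ref{thm:finite}, it
  suffices to show that $F$ is $\lambda$-maximal.

  Suppose that $F'$ is a proper open invariant subgroup of $F$ with
  $d_\lambda(F')\geq d_\lambda(F)$.  Let $i$ be so large that
  $F\cap U_i\leq\Phi(F')$, and choose $H$ as in the statement.  Put
  $N=H\cap U_i$ and $H'=F'N$.  Then $H=FN$, and
  \[
    H/N\Phi(H)\cong F/\Phi(F),\qquad H'/N\Phi(H')\cong F'/\Phi(F').
  \]
  Since $\Phi(H')\leq\Phi(H)$, the module $N\Phi(H')/\Phi(H')$ maps
  onto $N\Phi(H)/\Phi(H)$.  Therefore
  \[
    d_\lambda(H')-d_\lambda(F')\geq d_\lambda(H)-d_\lambda(F),
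  \]
  and $d_\lambda(H')\geq d_\lambda(P)$.  So $F'$ is good, a
  contradiction.
\end{proof}

An open subgroup of a uniform group need not be a lattice in the Lie
algebra.  The next lemma allows us to replace it by one.

\begin{lem}\label{lem:linear}
  Let a finite group $A$ act on a uniform pro-$p$ group $U$ with Lie
  algebra $\g$, and let $W$ be a one-dimensional $\F_pA$-module.  For
  every sufficiently small open $A$-invariant subgroup $N$ of $U$,
  there is an $A$-invariant lattice $M$ in $\g$ such that
  \[
    \dim\Hom_A(N/\Phi(N),W)\leq\dim\Hom_A(M/pM,W).
  \]
\end{lem}

\begin{proof}
  Let $n=\dim(U)$, and identify $U$ with a lattice in $\g$ as in
  \cite[Chapters~4 and~9]{DDMS}.  Powers become scalar multiples, $A$
  acts linearly, and $U_i:=U^{p^i}=p^iU$.  By the
  Baker--Campbell--Hausdorff formula there is $i_0$ such that, for
  $i\geq i_0$, the multiplicative and additive quotients $U_i/U_{i+n}$
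  coincide as groups.  Let $N\leq U_{i_0}$ and put $N_i=N\cap U_i$.

  The subspaces $\{x+pU\mid p^ix\in N\}$ increase with $i$ and exhaust
  $U/pU$.  Lifting a basis adapted to this flag, we find a basis
  $e_1,\dots,e_n$ of $U$ and integers $i_0\leq a_1\leq\dots\leq a_n$
  such that $x_j:=p^{a_j}e_j\in N$ and each $N_i$ is generated by the
  elements $p^{\max\{a_j,i\}}e_j$.  For $g\in A$ write
  $e_j^g=\sum_kg_{jk}e_k$.  Reading $x_j^g\in N_{a_j}$ modulo
  $U_{a_j+n}$, we obtain
  \begin{equation}\label{equ:val}
    v_p(g_{jk})\geq\min\{a_k-a_j,\,n\}.
  \end{equation}

  Divide $\{1,\dots,n\}$ into blocks by cutting between $j$ and $j+1$
  whenever $a_{j+1}-a_j\geq2$.  We shorten these gaps: put $b_1=0$ and
  $b_{j+1}=b_j+\min\{a_{j+1}-a_j,1\}$.  Let $M$ be the lattice with
  basis $y_j=p^{b_j}e_j$.  Then $y_j^g=\sum_kh_{jk}y_k$, where
  $h_{jk}=p^{b_j-b_k}g_{jk}$.  There are three cases.
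  \begin{itemize}
  \item If $j$ and $k$ lie in the same block, then
    $b_k-b_j=a_k-a_j<n$, so $h_{jk}\in\Z_p$ by \eqref{equ:val}.
  \item If $k$ lies in an earlier block, then $b_k<b_j$, so
    $h_{jk}\in p\Z_p$.
  \item If $k$ lies in a later block, then
    $b_k-b_j<\min\{a_k-a_j,n\}$, so $h_{jk}\in p\Z_p$ by
    \eqref{equ:val}.
  \end{itemize}
  Hence $M$ is $A$-invariant, and $M/pM$ is the direct sum of the
  submodules $M_B$ spanned by the $y_j$, $j\in B$, for the blocks $B$.

  For a block $B$, let $a$ and $a'$ be the least and the greatest
  $a_j$ with $j\in B$, so that $a'<a+n$.  The module
  $Q_B=N_a\Phi(N)/N_{a'+1}\Phi(N)$ is spanned by the $x_j$, $j\in B$,
  and the $Q_B$ are the factors of an $A$-invariant filtration of
  $N/\Phi(N)$.  For $j\in B$ consider
  $x_j^g=\sum_kp^{a_j}g_{jk}e_k$ in $U_a/U_{a'+1}$, where the sum can
  be read as a product.  The terms from earlier blocks are $p$th
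  powers of elements of $N$.  The terms from later blocks vanish, by
  \eqref{equ:val}.  Thus $x_j^g=\prod_{k\in B}x_k^{h_{jk}}$ in $Q_B$.
  So $Q_B$ is a quotient of $M_B$, and
  \[
    \dim\Hom_A(N/\Phi(N),W)\leq\sum_B\dim\Hom_A(Q_B,W)
    \leq\sum_B\dim\Hom_A(M_B,W). \qedhere
  \]
\end{proof}

\begin{pro}\label{pro:reduce}
  Let $\langle\alpha\rangle$ act on a pro-$p$ group $P$ of finite rank
  with Lie algebra $\g$.  Then there are a finite invariant subgroup
  $F\leq P$ and a lattice $M$ in $\g$, invariant under $F$ and
  $\alpha$, such that $d_\lambda(P)\leq d_\lambda(F\ltimes M)$.
\end{pro}

\begin{proof}
  Choose a uniform open characteristic subgroup $U$ of $P$, and apply
  Lemma~\ref{lem:descent} with $U_i=U^{p^i}$ and $i$ large.  As $U$ is
  torsion-free, $H=F\ltimes N$ with $N=H\cap U_i$.  Let
  $A=\langle\alpha\rangle\ltimes F$, and let $W=\F_p$ with $F$ acting
  trivially and $\alpha$ acting as $\lambda$.  Then
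  \[
    d_\lambda(H)=d_\lambda(F)+\dim\Hom_A(N/\Phi(N),W),
  \]
  and likewise for $F\ltimes M$.  Now apply Lemma~\ref{lem:linear}.
\end{proof}

The passage in the other direction is easy.

\begin{lem}\label{lem:lift}
  Let $F$ be a finite subgroup of a compact $p$-adic Lie group $G$,
  and let $M$ be an $F$-invariant lattice in $\g$.  Then $G$ has an
  open subgroup $F\ltimes N$, with $N$ a pro-$p$ group, which maps
  onto $F\ltimes M/pM$.
\end{lem}

\begin{proof}
  For large $i$ the set $N=\exp(p^iM)$ is an $F$-invariant uniform
  open subgroup, and $N/N^p\cong M/pM$ as $F$-modules.
\end{proof}

\section{Finite $p$-groups acting on lattices}

We use the following consequences of \cite[Propositions~3.3
and~3.5]{Kl}.
\begin{enumerate}
\item[(K1)] A $2$-subgroup of $\Sym(m)$ has rank at most $m/2$.
\item[(K2)] For odd $p$, a finite $p$-subgroup of $\GL_m(\Q_p)$ has
  rank at most $m/(p-1)$.
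\item[(K3)] For odd $\ell$, a finite $\ell$-subgroup of
  $\GL_m(\overline{\Q}_p)$ has rank at most $m$.
\end{enumerate}
For (K3), note that such a group is monomial, and so embeds in
$C_{\ell^a}\wr S$ for some $a$ and a Sylow $\ell$-subgroup $S$ of
$\Sym(m)$.

\begin{lem}\label{lem:irred}
  Let $V$ be a $\Q_2$-vector space of dimension $m\geq2$, and let
  $Q\leq\GL(V)$ be an irreducible finite $2$-group.
  \begin{enumerate}
  \item[(1)] Every $Q$-invariant lattice $M$ satisfies
    $d_Q(M)\leq m/2$.
  \item[(2)] There is an elementary abelian normal subgroup $E$ of $Q$
    with $\rk(Q/E)\leq m/2$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The only central involution of $Q$ is $-1$.  Recall that a finite
  $2$-group without a normal four-subgroup is cyclic, generalised
  quaternion, semidihedral, or dihedral of order at least $16$
  \cite[III.7.6]{Hu}.

  (1) If $Q$ is of one of these types, then $-1$ is a square in $Q$.
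  So $M$ is a free $\Z_2[\sqrt{-1}]$-module of rank $m/2$, and we are
  done.  Otherwise $Q$ has a normal four-subgroup
  $\langle-1,s\rangle$, and some $g\in Q$ interchanges the eigenspaces
  $V_\pm$ of $s$.  Put $M_\pm=M\cap V_\pm$ and
  $2^b=|M:M_+\oplus M_-|$.  The map $1+s$ induces an embedding of
  $M/(M_+\oplus M_-)$ into $M_+/2M_+$.  Hence $(1+s)M$ has index
  $2^{m/2-b}$ in $M_+$.  Now $I=2M+[M,Q]$ contains $(1+s)M$, and
  $M_-=M_+^g\leq M_++I$.  Therefore
  \[
    |M:I|=|M:M_++I|\cdot|M_+:M_+\cap I|\leq2^b\cdot2^{m/2-b}.
  \]

  (2) Choose a decomposition $V=V_1\oplus\dots\oplus V_h$ permuted by
  $Q$, with $h$ maximal.  Then $Q\leq Q_1\wr\Sym(h)$, where
  $Q_1\leq\GL(V_1)$ is an irreducible primitive $2$-group.  As seen in
  (1), primitivity excludes a normal four-subgroup.

  We claim that $\overline{Q}_1=Q_1/(Q_1\cap\{\pm1\})$ embeds in
  $\Sym(m_1)$, where $m_1=\dim V_1$.  This is clear if $m_1=1$.
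  Otherwise $Q_1$ has exponent $2^a\geq4$, and
  $m_1\geq[\Q_2(\zeta_{2^a}):\Q_2]=2^{a-1}$.  The group
  $\overline{Q}_1$ is cyclic of order $2^{a-1}$ or dihedral of order
  $2^a$.  So it acts faithfully on $2^{a-1}$ points, unless $Q_1$ is
  quaternion of order $8$.  In that case $m_1=4=|\overline{Q}_1|$,
  because the Hamilton quaternions over $\Q_2$ form a division
  algebra.  This proves the claim.  For $E=Q\cap\{\pm1\}^h$, the
  quotient $Q/E$ now embeds in $\Sym(m_1)\wr\Sym(h)\leq\Sym(m)$, and
  (K1) applies.
\end{proof}

For odd $p$, the inequality in the next proposition is essentially
\cite[Proposition~4.1]{Kl}.  We include a proof because we need the
case of equality.

\begin{pro}\label{pro:lattice}
  Let a finite $p$-group $F$ act on a lattice $M$ in an
  $n$-dimensional $\Q_p$-vector space $V$.
  \begin{enumerate}
  \item[(1)] There is a subgroup $D\leq F$, all of whose squares act
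    trivially on $V$, such that $d(F)+d_F(M)\leq d(D)+n$.
  \item[(2)] Suppose that $p$ is odd, that $F\neq1$ acts faithfully
    and that $d(F)+d_F(M)=n$.  Then $p=3$, $F\cong C_3^k$ for some
    $k$, and $\codim V^F=2k$.
  \end{enumerate}
\end{pro}

\begin{proof}
  Decompose $V$ into irreducible summands.  Let $V_1,\dots,V_k$ be
  those of dimension greater than $1$, let $m_j=\dim V_j$, and let
  $Q_j$ be the image of $F$ in $\GL(V_j)$.  Intersecting $M$ with a
  composition series of $V$, we obtain invariant lattices $M_j$ in
  $V_j$ with
  \begin{equation}\label{equ:sum}
    d_F(M)\leq n-\sum m_j+\sum d_{Q_j}(M_j).
  \end{equation}

  Suppose that $p=2$.  Choose $E_j\trianglelefteq Q_j$ as in
  Lemma~\ref{lem:irred}, and let $D$ be the kernel of
  $F\to\prod Q_j/E_j$.  Its squares act trivially on $V$.  We have
  $d(F)\leq d(D)+\sum m_j/2$ and $d_F(M)\leq n-\sum m_j/2$, which
  gives~(1).

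  Suppose that $p$ is odd, and let $D$ be the kernel of the action.
  Then $F/D$ embeds in $\prod Q_j$, so $d(F)\leq d(D)+\sum m_j/(p-1)$
  by (K2).  A central element $\zeta\in Q_j$ of order $p$ makes $M_j$
  a free $\Z_p[\zeta]$-module of rank $m_j/(p-1)$, so
  $d_{Q_j}(M_j)\leq m_j/(p-1)$.  Now \eqref{equ:sum} gives (1).

  In the situation of (2) we must have $p=3$, and all these estimates
  are equalities.  Thus $Q_j$ acts trivially on $M_j/(1-\zeta)M_j$.
  As $(1-\zeta)^2M_j=3M_j$, its image in $\GL(M_j/3M_j)$ is elementary
  abelian.  Reduction modulo $3$ is injective on finite subgroups, and
  $Q_j$ has cyclic centre.  Hence $Q_j\cong C_3$ and $m_j=2$.  So $F$
  embeds in $C_3^k$ and $d(F)=k$.
\end{proof}

\section{Computing the $p$-rank and the rank}

Let $G$ be a compact $p$-adic Lie group of dimension $n$.  An element
of finite order acts trivially on $\g$ if and only if it centralises
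an open subgroup, that is, has finitely many conjugates.  By Dicman's
lemma this happens if and only if it lies in $\pi(G)$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
  Choose an open pro-$p$ subgroup $P$ with $d(P)=\rk_p(G)$.
  Proposition~\ref{pro:reduce}, with $\alpha=1$, and
  Proposition~\ref{pro:lattice}(1) give
  \[
    d(P)\leq d(F)+d_F(M)\leq d(D)+n,
  \]
  where $D$ is a finite $p$-subgroup whose squares lie in $\pi(G)$.

  Conversely, let $D$ be any such subgroup.  It acts on $\g$
  diagonally with respect to some basis, with eigenvalues $\pm1$, and
  trivially if $p$ is odd.  If $M$ is the lattice spanned by this
  basis, then $D$ acts trivially on $M/pM$.  Lemma~\ref{lem:lift}
  gives $\rk_p(G)\geq d(D)+n$.
\end{proof}

To pass from Sylow subgroups to the whole group we use a result of
Lucchini \cite[Theorem~3 and Corollary~4]{Lu}, in the form given in
\cite[proof of Theorem~2.1]{CK}.

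\begin{thm}[Lucchini]\label{thm:luc}
  Let $G$ be a profinite group of finite rank, and put
  $r=\max_\ell\rk_\ell(G)$.  Then $r\leq\rk(G)\leq r+1$.  If
  $\rk(G)=r+1$, then there are an odd prime $\ell$ and a prime $q$
  such that some open subgroup of $G$ maps onto $C_q\ltimes C_\ell^r$,
  with $C_q$ acting faithfully by scalars.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
  Finite subgroups of $G$ act faithfully on $\g$.  So (K3) gives
  $\rk_\ell(G)\leq n$ for odd $\ell\neq p$.  By Theorem~\ref{thm:A},
  the number $r=\max_\ell\rk_\ell(G)$ equals $n+e$ if $p=2$, and
  $\max\{n,\rk_2(G)\}$ if $p$ is odd.  It suffices to prove:
  \begin{enumerate}
  \item[(i)] if $\rk(G)=r+1$, then $p$ is odd, $r=n$ and
    $\varepsilon(G)=1$;
  \item[(ii)] if $p$ is odd and $\varepsilon(G)=1$, then
    $\rk(G)\geq n+1$.
  \end{enumerate}

  (i) Let $H\to C_q\ltimes C_\ell^r$ be as in Theorem~\ref{thm:luc},
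  and let $P$ be a Sylow pro-$\ell$ subgroup of the preimage of
  $C_\ell^r$.  By the Frattini argument, some pro-$q$ element $g\in H$
  normalises $P$ and acts on its quotient $C_\ell^r$ as a scalar
  $\lambda$ of order $q$.

  Assume that $\ell\neq p$.  Then $P$ is finite, and we regard it as a
  subgroup of $\GL(\g\otimes\overline{\Q}_p)$.  The scalar matrices in
  $P$ commute with $g$, so they map trivially to $C_\ell^r$.  Let $Z$
  be a finite $\ell$-group of scalar matrices which is not contained
  in $P$.  Then $PZ$ maps onto $C_\ell^r\times Z/(Z\cap P)$ and needs
  more than $r\geq n$ generators, contrary to (K3).

  So $\ell=p$.  Hence $p$ is odd, $r=n$, the subgroup $P$ is open, and
  $g$ has finite order.  Apply Proposition~\ref{pro:reduce} with
  $\alpha=g$.  Together with Proposition~\ref{pro:lattice}(1) it gives
  \[
    n\leq d_\lambda(P)\leq d_\lambda(F\ltimes M)
    \leq d(F)+d_F(M)\leq n .
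  \]
  Thus $g$ acts as $\lambda$ on $F/\Phi(F)$ and on $M/(pM+[M,F])$.
  The latter module maps onto $M_0/pM_0$, where $M_0$ is the
  projection of $M$ to $\g^F$ along $[\g,F]$.  As the order of $g$ is
  prime to $p$, it acts on $\g^F$ as the Teichm\"uller lift of
  $\lambda$.  If $F=1$, then (a) holds.  Otherwise
  Proposition~\ref{pro:lattice}(2) shows that $p=3$, so $\lambda=-1$,
  and that (b) holds.

  (ii) The semidirect product of $C_p^n$ with a non-trivial group of
  scalars needs $n+1$ generators.  In case (a), Lemma~\ref{lem:lift}
  provides such a section at once.

  In case (b), let $g$ be the inverting element.  We have
  $\g=\g^F\oplus V_1\oplus\dots\oplus V_k$, where each $V_j$ is a copy
  of $\Q_3(\sqrt{-3})$ on which $F$ acts by cube roots of unity.  As
  $F$ is faithful, the kernels of these $k$ actions are distinct.  So
  $g$ preserves each $V_j$, and it acts there as
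  $v\mapsto u_j\bar v$, where $u_j$ is a unit and the bar denotes
  Galois conjugation.  For one of the two lattices
  $M_j=\Z_3[\sqrt{-3}]$ and $M_j=\sqrt{-3}\,\Z_3[\sqrt{-3}]$, it
  therefore acts as $-1$ on $M_j/[M_j,F]=M_j/\sqrt{-3}M_j$.  Let $M$
  be the sum of these lattices and a lattice in $\g^F$.  Then $g$
  inverts $F\times M/(3M+[M,F])\cong C_3^n$.  Now apply
  Lemma~\ref{lem:lift} to $\langle g\rangle F$ and $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
  For $p=2$, elementary abelian $2$-subgroups act faithfully and
  diagonalisably on $\g$, so $e\leq n$.  Equality holds for
  $(C_2\ltimes\Z_2)^n$.  For odd $p$, the largest rank of a finite
  $2$-subgroup $S$ of $\GL_n(\Z_p)$ is $\lfloor3n/2\rfloor$ if
  $p\equiv1\bmod4$, and $n$ if $p\equiv3\bmod4$
  \cite[Theorem~1.7]{Kl}.  Theorem~\ref{thm:B} gives the upper bound.
  The groups $S\ltimes\Z_p^n$ and $\{\pm1\}\ltimes\Z_p^n$ show that it
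  is attained; compare \cite[Remark~1.5]{Kl}.
\end{proof}

\section{Generating Bieberbach groups}

An $n$-dimensional Bieberbach group is a torsion-free group $\Gamma$
with a normal subgroup $T\cong\Z^n$ such that $Q=\Gamma/T$ is finite
and acts faithfully on $T$.  A theorem of Kassabov and Nikolov on
virtually abelian groups \cite[Theorem~2]{KN} states that
\begin{equation}\label{equ:KN}
  d(\Gamma)\leq\max\bigl\{\max_pd(\Gamma/pT),\
  1+\min_pd(\Gamma/pT)\bigr\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
  For $n\leq2$ the group $\Gamma$ is free abelian or the Klein bottle
  group, so let $n\geq3$ and $Q\neq1$.  Every element of $Q$ has the
  eigenvalue $1$ on $T$, because each $\gamma\in\Gamma\setminus T$
  centralises its non-trivial power $\gamma^{|Q|}\in T$.  In
  particular, $-1\notin Q$.

  Since $Q\times\{\pm1\}\leq\GL_n(\Z_3)$, we have $\rk_2(Q)\leq n-1$
  by \cite[Theorem~1.7]{Kl}.  For odd $\ell$, (K2) gives
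  $\rk_\ell(Q)\leq\lfloor n/2\rfloor\leq n-2$.  Hence $d(Q)\leq n-1$
  by Theorem~\ref{thm:luc}.

  The compact $p$-adic Lie group $G_p=\varprojlim\Gamma/p^iT$ is an
  extension of $T\otimes\Z_p$ by $Q$, and $\pi(G_p)=1$.  It has no
  element of order $p$, because $H^2(C,T)\to H^2(C,T\otimes\Z_p)$ is
  an isomorphism for every $C\leq Q$ of order $p$.  So $e=0$ for
  $p=2$, and $\varepsilon(G_p)=0$ and $\rk_2(G_p)<n$ for odd $p$.
  Theorem~\ref{thm:B} gives $d(\Gamma/pT)\leq\rk(G_p)=n$ for all $p$.

  Now fix a prime $p\equiv1\bmod|Q|$.  By \eqref{equ:KN} we may assume
  that $d(\Gamma/pT)=n$.  Let $m_\chi$ be the multiplicity in
  $T\otimes\mathbb{C}$ of an irreducible character $\chi$ of $Q$.
  Gasch\"utz's formula \cite{Ga}, applied to the coprime extension
  $\Gamma/pT\cong Q\ltimes T/pT$, reads
  \[
    d(\Gamma/pT)=\max\bigl\{d(Q),\ m_1,\
    1+\max_{\chi\neq1}\lceil m_\chi/\chi(1)\rceil\bigr\}.
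  \]
  The first two entries are less than $n$, so $m_\chi>(n-2)\chi(1)$
  for some $\chi\neq1$.  As $m_\chi\chi(1)\leq n$, the character of
  $T$ is $(n-1)\chi+\psi$ with $\chi$ and $\psi$ linear, and $\chi$ is
  rational.  Since $Q=\ker\chi\cup\ker\psi$, we get $\psi=1$ and
  $|Q|=2$.  So $\Gamma$ maps onto $\Z$, with a kernel $K$ such that
  $Q$ inverts $K\cap T\cong\Z^{n-1}$.  An element of $K\setminus T$
  would invert its own square and have order $2$.  Hence $K\leq T$,
  and $d(\Gamma)\leq n$.
\end{proof}

\end{document}
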